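# On pinch-off for two-phase free boundary Darcy flow in porous media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the interface between two fluids of equal viscosity in a porous medium can touch itself in finite time, without surface tension or forcing. In particular, an analytic drop can break in two. Near the collapse time $T$, the width of the neck is comparable to $T-t$ and the curvature to $(T-t)^{-1}$. We find the singularity in an asymptotic model for thin layers and then construct it for the full Muskat problem.

## 1. Introduction

Whether a fluid interface can touch itself is a basic question about free boundary flows. We study it for the Muskat problem [18] with equal viscosities and no surface tension,
$$\partial_t\rho+u\cdot\nabla\rho=0,\qquad u=-\nabla p-\rho e_2,\qquad \nabla\cdot u=0. \tag{1.1}$$
The density takes two values, whose difference we normalize to $2$. The interface is either closed, or $2\pi$-periodic in $x_1$ and regarded as a closed curve in the cylinder. If the heavier fluid lies to the left of the curve $z(\cdot,t)$, then (1.1) reduces to the contour equation [4, 7]
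$$\big(\partial_t z-u[z](z)\big)\wedge\partial_\alpha z=0,\qquad u[z](x)=\int_{\mathbb T}K(x-z(\beta))\,\partial_\beta z(\beta)\,d\beta. \tag{M}$$
Here $a\wedge b=a_1b_2-a_2b_1$, the integral is a principal value on the curve, and the kernels for closed and periodic curves are, respectively,
$$K(x)=\frac{x_1}{\pi(x_1^2+x_2^2)},\qquad K(x)=\frac{\sin x_1}{2\pi(\cosh x_2-\cos x_1)}.$$

Several kinds of breakdown are known. Castro, Córdoba, Fefferman, Gancedo & López-Fernández [4] showed that a graph can turn over. Once the curve is not a graph, analytic curves are the natural class for local solvability, and smoothness can later be lost [2]. Zlatoš [20] found singularities for interfaces touching an impermeable bottom. For a single fluid, Castro, Córdoba, Fefferman & Gancedo [3] constructed splash singularities, in which a smooth curve touches itself.

For two fluids, the results on self-intersection have been negative. Córdoba & Gancedo [8] excluded squirt singularities. Gancedo & Strain [10] excluded collapse at a point while the curvature stays bounded (see [9] for two-fluid Euler interfaces). These theorems leave open a self-intersection accompanied by curvature blow-up. With surface tension, pinch-off has been investigated through thin film models and simulations [5, 13].

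Granero-Belinchón & Scrobogna [14] studied an asymptotic model of Darcy flow and suggested looking for new singularities in such models first. We follow this suggestion with a different model, adapted to thin layers, and then return to (M).

### 1.1. Functional spaces

On the line, $\mathcal H$ is the Hilbert transform, with symbol $-i\operatorname{sgn}k$, and $\Lambda=\mathcal H\partial$. We write $\langle\sigma\rangle=(1+\sigma^2)^{1/2}$, $I_n=(n-1,n+1)$, and
$$\|f\|_{H^j_1}=\|\langle\sigma\rangle f\|_{H^j},\qquad \|f\|_{H^1_{ul}}=\sup_{n\in\mathbb Z}\|f\|_{H^1(I_n)},\qquad L^2_1=H^0_1.$$
The Hilbert space $\mathcal X$ consists of real pairs $(y,w)$, with $y$ odd and $w$ even, such that
$$\|(y,w)\|_{\mathcal X}^2=\|y'\|_{L^2_1}^2+\|w\|_{H^1_1}^2<\infty .$$
Its norm controls $y$ and $w$ uniformly. The letter $C_*$ denotes absolute constants. The standard tools we use are stated in the Appendix.

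### 1.2. A word on scaling

In the plane, (M) is invariant under $z\mapsto\lambda z(\alpha,t/\lambda)$. In both geometries it is invariant under $z\mapsto z(-\alpha,-t)$ and under the reflection $x_2\mapsto-x_2$. A collapsing neck can therefore be obtained from one that opens.

A thin, nearly horizontal heavy layer $|x_2-m|<h$ slides down its own slope and sinks under its weight. Formally,
$$\partial_th=2\partial_x(h\,\partial_xm),\qquad \partial_tm=-2\Lambda h .$$
The ansatz $h=tH(\xi)$, $\partial_xm=V(\xi)$, $\xi=x/t$ gives
$$\big((\xi+2V)H\big)_\xi=2H,\qquad \xi V_\xi=2\Lambda H_\xi. \tag{1.2}$$
This formal derivation serves only as motivation. The useful feature of (1.2) is a maximum principle for $H_\xi$.

## 2. Main results & Discussion

### 2.1. Results for closed and periodic interfaces

A *splash curve* is a regular, real analytic, closed or periodic curve $\gamma$ with exactly one double point. At that point we require its two arcs to have horizontal tangents and opposite directions, and their vertical distance to vanish exactly to second order. An example is the dumbbell $\gamma(\alpha)=(\sin\alpha,-\sin^2\alpha\cos\alpha)$. Either fluid may fill the neck.

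**Theorem 2.1.** *Let $\gamma$ be a splash curve with $\gamma(\alpha_1)=\gamma(\alpha_2)$, and let $\varepsilon_0>0$. There exist $T>0$ and a continuous family of curves $z(\cdot,t)$, $0\le t\le T$, with $\|z(t)-\gamma\|_{W^{1,\infty}}\le\varepsilon_0$, such that:*

1. *For $t<T$, the curve $z(\cdot,t)$ is regular, embedded and real analytic, and $z$ solves (M).*
2. *$z(\alpha_1,T)=z(\alpha_2,T)$. This is the only double point, and $z(\cdot,T)$ is analytic elsewhere. At the double point the two arcs are tangent to translates of $x_2=a_\pm|x_1|$, with $a_-<a_+$.*
3. *If $\kappa$ denotes the curvature, then*
$$|z(\alpha_1,t)-z(\alpha_2,t)|\asymp T-t,\qquad \|\kappa(t)\|_{L^\infty}\asymp (T-t)^{-1}.$$

For the dumbbell, this is a drop that pinches off into two drops. The theorem also shows that the curvature hypothesis in [10] cannot be dropped for closed or overturned interfaces.

### 2.2. Results for self-similar layers

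The singularity is modelled on the following exact solution.

**Theorem 2.2.** *For every small $\delta>0$ there are even real functions $F_-<F_+$, a point $q=(0,q_2)$ above their graphs, and constants $c,C,\vartheta_0>0$ with the following properties.*

1. *$F_\pm$ are holomorphic in $\{|\operatorname{Im}x|<\vartheta_0(1+|\operatorname{Re}x|)\}$, and $|F_\pm'|\le C_*\delta$ there.*
2. *$c\langle x\rangle\le F_+-F_-\le C_*\delta\langle x\rangle$ on $\mathbb R$, and the limits $F'_\pm(+\infty)$ exist.*
3. *Let $\Omega=\{F_-(x_1)<x_2<F_+(x_1)\}$. With the planar kernel, set*
$$u(x)=\int_{\partial\Omega}\big(K(x-z)-K(q-z)\big)\,dz .$$
*Then $u(x)-x$ is tangent to $\partial\Omega$. Moreover, $|\nabla u|\le C/\langle x\rangle$ off $\partial\Omega$, and both traces of $u_1$ on $\partial\Omega$ are bounded by $C_*\delta$.*

Thus the heavy layer $t\Omega$ solves the Muskat problem in a vertically translating frame.

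### 2.3. Discussion

Section 3 treats the thin layer model. Section 4 proves Theorem 2.2 by a fixed point argument whose limit as $\delta\to0$ is that model. Section 5 inserts the self-similar neck into a global curve. One side of the neck is parabolic forward in time, the other is parabolic backward in time, and the equation changes type along the rest of the curve. We therefore split the error into a part near the neck, treated by the Mellin transform, and a remainder, treated by a Cauchy–Kovalevskaya argument.

Self-similar solutions with a single interface were constructed in [11]. Self-similar contact of two corners for capillary water waves appears in [1]. We borrow several ideas: time reversal to produce singularities [3, 19], complex domains of variable width [2], the Schwarz function of a two-phase interface [15], Lewy's reflection method [17], and Kondratiev's Mellin method [16].

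The Rayleigh–Taylor condition fails on one side of any horizontal neck. Our data are therefore special analytic curves, and we claim no stability. The theorem does not address singularities of interfaces that remain graphs, which is a different question raised in [14].

## 3. Thin layer system

For constants $c_1,C_1$ chosen below, let
$$\mathcal K=\Big\{(y_0,w_0)\in\mathcal X:\ -\tfrac12\le y_0\le4\text{ on }[0,\infty),\ \ y_0\ge c_1\text{ on }[1,\infty),\ \ \|(y_0,w_0)\|_{\mathcal X}\le C_1\Big\}.$$
This set is convex and weakly compact. To each of its elements we associate functions of $\sigma\in\mathbb R$:
$$H=\exp\int_0^\sigma y_0,\qquad V=\int_0^\sigma w_0,\qquad \xi=\int_0^\sigma H,\qquad U=\frac2H\int_0^\sigma H^2 .$$
Primes denote $\sigma$-derivatives. Note that $y_0=H_\xi$. For $\sigma\ge0$ we have $\frac12\le H\le1+4\xi$. With constants depending only on $c_1$,
$$H\asymp\langle\xi\rangle,\qquad U\asymp\xi,\qquad H\ge ce^{c_1\sigma}.$$
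Also $U/\xi\to1$ as $\sigma\to\infty$, uniformly on $\mathcal K$.

The first equation in (1.2) says that $E:=U-2V-\xi$ vanishes. We truncate this defect. Fix a continuous $\chi:[0,\infty)\to[0,1]$ that equals $1$ on $[0,\frac14]$ and $0$ on $[\frac12,\infty)$, and set
$$e=\sup|E_\xi|=\sup\big|1-(Uy_0+2w_0)/H\big|,\qquad B=\xi+\chi(e)E.$$
Then $\frac12\le B_\xi\le\frac32$. Weak convergence in $\mathcal K$ implies uniform convergence of $y_0$, $w_0$ and $U/H$, so $e$ is weakly continuous.

Consider the linear system for $(y,w)\in\mathcal X$,
$$Bw=2H\Lambda_\xi y,\qquad 2(Hw)'+HUy'=0, \tag{3.1}$$
where $\Lambda_\xi$ acts in the variable $\xi$.

**Proposition 3.1.** *One can choose $c_1,C_1$ so that $\mathcal K\neq\emptyset$ and the following hold for all $(y_0,w_0)\in\mathcal K$ and all solutions of (3.1).*

1. *If $w(0)=0$, then $(y,w)=0$.*
2. *If $w(0)=\frac12$, then $0\le y\le\pi$ on $[0,\infty)$, $y\ge2c_1$ on $[1,\infty)$, and $\|(y,w)\|_{\mathcal X}\le C_1/2$.*
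3. *If $w(0)=\frac12$ and $(y,w)=(y_0,w_0)$, then $e=0$.*

### 3.1. Proof of Proposition 3.1

#### Step 1: maximum principle

We use $\xi$ as the variable. The first equation gives $y\in H^2_{loc}$. Since $HU=2\int_0^\xi H\,d\xi'$, integrating the second equation yields
$$\mathcal Ly:=\frac{4H^2}{B}\Lambda y+2\int_0^\xi H(\xi')\big(y(\xi)-y(\xi')\big)\,d\xi'=2w(0),\qquad \xi>0 .$$
Suppose an odd function of at most linear growth attains a positive maximum over $[0,\infty)$ at $\xi_0$. Then $\Lambda$ of it is positive at $\xi_0$, because $|\xi_0-\xi'|^{-2}>|\xi_0+\xi'|^{-2}$ for $\xi'>0$. Hence $\mathcal L$ of it is positive there. Moreover, $\mathcal L\xi>0$.

Applying this to $y-s\xi$ and letting $s\downarrow0$, we see that a bounded odd function with $\mathcal Ly\le0$ is nonpositive on $[0,\infty)$. This proves part 1.

Now let $w(0)=\frac12$. Since $\Lambda\arctan\xi=\xi/(1+\xi^2)$,
$$\mathcal L\arctan\xi\ge\frac1{2(1+\xi^2)}+\frac12\log(1+\xi^2)\ge\frac12 .$$
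Thus $y\le2\arctan\xi$.

Let $\psi$ be smooth, odd, nondecreasing and equal to $1$ on $[\frac12,\infty)$. Then $|\Lambda\psi|\le C_*\xi/\langle\xi\rangle^2$, so $\mathcal L\psi\le C_*$. Hence $y\ge2c_1\psi$ for an absolute constant $c_1>0$, which we now fix. As $\xi\ge\frac12$ when $\sigma\ge1$, the pointwise bounds in part 2 follow.

#### Step 2: weighted estimates

The constants in this step do not depend on $C_1$. Put $\kappa=y_\xi$, $p=2Hw$ and $A=4H^2/B$. Then $p=A\mathcal H\kappa$ and $p_\xi=-HU\kappa$. The second equation in (3.1) shows that $\langle\xi\rangle^{3/2}\kappa\in L^2(d\xi)$.

Using $\Lambda(\xi\kappa)=\xi\Lambda\kappa+\mathcal H\kappa$, we find
$$\Lambda(\xi\kappa)+\frac{UB}{4H}\,\xi\kappa=\Big(1-\frac{\xi A_\xi}{A}\Big)\mathcal H\kappa,\qquad \frac{UB}{4H}\asymp\frac{\xi^2}{\langle\xi\rangle},\qquad \Big|\frac{\xi A_\xi}A\Big|\le C .$$
Test this equation with $\omega\xi\kappa$, where $\omega\ge0$ runs through smooth compact truncations of $\langle\xi\rangle^{1/2}$. These satisfy $|\Lambda\omega|\le C$. The inequality $f\Lambda f\ge\frac12\Lambda(f^2)$ of [6] gives
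$$\|\langle\xi\rangle^{7/4}\kappa\|_{L^2}\le C\|\langle\xi\rangle^{3/2}\kappa\|_{L^2}.$$
Absorbing the contribution of large $\xi$, the left side is at most $C\|\kappa\|_{L^2(-R,R)}$ for a fixed $R$.

This local norm is bounded. Indeed, $|y|\le\pi$ bounds $p$ locally, and hence also $\Lambda y=p/A$. It follows that
$$|p|\le1+\int_0^{|\xi|}HU|\kappa|\,d\xi'\le C\langle\xi\rangle^{3/4}.$$
Therefore $|w|\le CH^{-1/4}$ and $\int H^{1/2}(Hy')^2\,d\sigma\le C$. Since $w'=-y_0w-Uy'/2$ and $H$ grows exponentially, $\|(y,w)\|_{\mathcal X}\le C$. Choosing $C_1$ large proves part 2.

For part 3, note that $H^2E_\xi=H^2-HUy-2Hw$. This vanishes at $0$, and its derivative vanishes by (3.1). ∎

## 4. Self-similar system

In this section we identify $\mathbb R^2$ with $\mathbb C$. Unless stated otherwise, constants are uniform on $\mathcal K$ and in small $\delta$. The symbol $O(1)$ denotes a function bounded in $H^1_{ul}$.

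### 4.1. Proof of Theorem 2.2

#### Step 1: conformal formulation

Let $\epsilon=\delta^2$ and $\Sigma=\{\zeta=\sigma+i\tau:|\tau|<\epsilon\}$. We write $f_\pm$ for the traces at $\tau=\pm\epsilon$, and set
$$\{f\}=\tfrac12(f_++f_-),\qquad [f]=\tfrac12(f_+-f_-).$$
With $D=-i\partial_\sigma$, define
$$\mathcal T=\frac{\tanh\epsilon D}{\epsilon D},\qquad J=\frac{1+e^{-2\epsilon|D|}}2 .$$
A bounded holomorphic function on $\Sigma$ satisfies $[f]=i\epsilon\mathcal T\{f\}'$.

Given $(y_0,w_0)\in\mathcal K$, define the holomorphic functions
$$\lambda=\frac{e^{-\tau D}}{\cosh\epsilon D}(\log H+i\delta V),\qquad Z(\zeta)=\int_0^\zeta e^\lambda .$$
On each horizontal line, $\lambda=\log H+i\delta V+\epsilon O(1)$ and $\lambda'=O(1)$. The tangent angles of the image boundary are
$$\theta_\pm=\operatorname{Im}\lambda_\pm=\delta V\pm\epsilon\mathcal Ty_0 .$$
Since $|\arg Z'|\le C\delta$,
$$|Z(\zeta)-Z(\zeta')|\ge\frac12\int_{[\zeta,\zeta']}|Z'|\,|d\zeta|. \tag{4.1}$$
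Thus $Z$ maps $\Sigma$ conformally onto the region between two even graphs.

Let $u$ be the velocity generated by this heavy region, renormalized at a point of the vertical axis. We have $K(x)=\frac1{2\pi}(x^{-1}+\bar x^{-1})$. Cauchy's formula and an integration by parts show that $\bar u$ is holomorphic off the boundary, with
$$\frac{d\bar u}{dx}=\frac i\pi\int_{\partial Z(\Sigma)}\frac{e^{-2i\theta}\,d\theta}{z-x},\qquad \bar u_{in}-\bar u_{out}=i(1-e^{-2i\theta}). \tag{4.2}$$

Next solve $\Delta\varphi=2|Z'|^2$ in $\Sigma$, with $\partial_\tau\varphi=0$ on $\partial\Sigma$ and $\varphi$ even in $\sigma$, of growth $O(e^{9|\sigma|})$. Put $P=2\partial_\zeta\varphi$. Then $\partial_{\bar\zeta}P=|Z'|^2$, and $P_\pm$ are real and odd.

The $\tau$-average of $\varphi$ is obtained by integrating twice. For the remainder $\varphi_1$, the energy estimate and Poincaré's inequality across the strip give
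$$\epsilon^{-1}\|\nabla\varphi_1\|+\|\nabla^2\varphi_1\|\le C\big\||Z'|^2\big\|$$
in $L^2(\Sigma)$ with weight $e^{-9\langle\sigma-n\rangle}$. The same holds after two $\sigma$-derivatives. Taking traces, we obtain
$$P_\pm'=2H^2+\epsilon H^2O(1),\qquad U_\pm:=P_\pm/|Z'_\pm|=U+\epsilon H\,O(1). \tag{4.3}$$

For $(y,w)\in\mathcal X$, set
$$\eta=\mathcal Ty',\qquad k_\pm=\delta w\pm\epsilon\eta,\qquad g_\pm=e^{-2i\theta_\pm}k_\pm,$$
$$\Xi(\zeta)=\frac1{2\pi i}\int_{\partial\Sigma}\frac{Z'(\zeta)\,g(\zeta')}{Z(\zeta')-Z(\zeta)}\,d\zeta' .$$
For fixed $\delta$, the map $(y,w)\mapsto k_\pm$ is an isomorphism onto pairs of even functions in $H^1_1$. We consider the linear problem
$$2\operatorname{Im}(e^{i\theta_\pm}\Xi_\pm)+\delta U_\pm k_\pm+\epsilon(B-U+2V)w=0, \tag{4.4}$$
with the normalization
$$Z'\Xi=\tfrac\delta2\big(\partial_\sigma P-|Z'|^2\big)\quad\text{at }\zeta=i\epsilon. \tag{4.5}$$
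Both sides of (4.5) are real by symmetry, and the right side equals $\frac\delta2+O(\delta\epsilon)$.

Suppose that $(y,w)=(y_0,w_0)$ solves (4.4)–(4.5) and that $e\le\frac14$. Then the last term of (4.4) vanishes, $k_\pm=\theta_\pm'$, and $(\bar u\circ Z)'=-2\Xi$. The function
$$h=\bar u\circ Z-\delta(\bar Z-P/Z')$$
is holomorphic, and
$$Z'h'=-2Z'\Xi+\delta\big(\partial_\sigma P-|Z'|^2-P\lambda'\big).$$
By (4.4), this is real on $\partial\Sigma$. It extends by reflection to an entire $4i\epsilon$-periodic function of growth $O(e^{9|\sigma|})$, which must be constant. By (4.5) it is zero.

So $h$ is constant, and it is purely imaginary by symmetry. Since $P_\pm$ are real, $u(z)-\delta z+c_0e_2$ is tangent to $\partial Z(\Sigma)$ for some $c_0\in\mathbb R$. The velocity is invariant under dilations. Hence a vertical translate $\Omega$ of $\delta Z(\Sigma)$ has the tangency property in Theorem 2.2. It remains to find such a fixed point and to prove the stated bounds.

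#### Step 2: expansion of the linear problem

Let $(y,w)$ solve (4.4) with $\|(y,w)\|_{\mathcal X}=1$. Set $H_n=H(n)$ and
$$N_n=\|w\|_{H^1(I_n)}+\|\eta\|_{L^2(I_n)}+\epsilon\|\eta\|_{H^1(I_n)}.$$
Then $\sum\langle n\rangle^2N_n^2\asymp1$. We write $\mathcal R$ for any function satisfying
$$\|\mathcal R\|_{H^j(I_n)}\le C\big(1+\|\eta\|_{H^j(n-9,n+9)}\big),\qquad j=0,1 .$$
In particular, $\epsilon\mathcal R=O(1)$. We write $\mathcal E$ for any expression $O(1)w+\delta O(1)\eta$, so that
$$\|\mathcal E\|_{L^2(I_n)}+\delta\|\mathcal E\|_{H^1(I_n)}\le CN_n .$$

The nonsingular part of the kernel of $\Xi$ is
$$G(\zeta,\zeta')=\frac{Z'(\zeta)}{Z(\zeta')-Z(\zeta)}-\frac1{\zeta'-\zeta}=-\partial_\zeta\log\int_0^1Z'(\zeta+s(\zeta'-\zeta))\,ds .$$
It is $O(1)$ as a function of $\sigma$, uniformly in $\zeta'$. For $|\sigma-\sigma'|\ge1$, this follows from the first formula and (4.1). Otherwise it follows from the second formula, (4.1) and $\lambda'=O(1)$.

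Let $\tilde G$ be the mean of the four traces of $G$. Replace $\delta V$ by $sV$ in $\lambda$, keeping $\epsilon$ fixed. The preceding bound holds for complex $s$ in a fixed disc, and $\tilde G$ is real when $s=0$. Cauchy's estimate therefore gives $\operatorname{Im}\tilde G=\delta O(1)$.

Compute the flat Cauchy integral in Fourier variables, and use $[G]=i\epsilon\mathcal T\partial_{\sigma'}\{G\}$ in the variable $\zeta'$. This gives
$$\{\Xi\}=J\big(\{g\}-i\mathcal H[g]\big)+\frac i\pi\int\tilde G\,\big([g]-i\epsilon\mathcal T\{g\}'\big)\,d\sigma' .$$
With $\beta=2\epsilon\mathcal Ty_0$,
$$\{g\}=e^{-2i\delta V}(\delta w\cos\beta-i\epsilon\eta\sin\beta),\qquad [g]=e^{-2i\delta V}(\epsilon\eta\cos\beta-i\delta w\sin\beta).$$
In particular, $\|[g]-i\epsilon\mathcal T\{g\}'-\epsilon\eta\|_{L^1}\le C\delta^3$. Write $\{\Xi\}=\delta a+i\epsilon b$ with $a,b$ real. By (A1),
$$a=Jw+\epsilon\mathcal R,\qquad b=-J\mathcal H\eta-2J(Vw)+\frac1\pi\int\operatorname{Re}\tilde G\,\eta\,d\sigma'+\delta O(1)+\epsilon\mathcal R. \tag{4.6}$$
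All of $a$, $b$, $\epsilon\mathcal Ta'$ and $\epsilon\mathcal Tb'$ are of type $\mathcal R$.

Insert $\Xi_\pm=\delta a+i\epsilon b\pm(i\epsilon\delta\mathcal Ta'-\epsilon^2\mathcal Tb')$ and (4.3) into (4.4). Its mean divided by $\epsilon$, and its half difference divided by $\epsilon\delta$, are
$$Bw+2b+2V(a+w)=\epsilon\mathcal R+\epsilon H\mathcal E, \tag{4.7}$$
$$U\eta+2\mathcal Ta'+2(\mathcal Ty_0)a=\epsilon\mathcal R+O(1)\epsilon\mathcal Ta'+O(1)\epsilon\mathcal Tb'+\delta H\mathcal E. \tag{4.8}$$
Consequently,
$$Bw-2J\mathcal H\eta=O(1)+\epsilon H\mathcal E,\qquad U\eta+2\mathcal T\partial Jw=\mathcal R+\delta H\mathcal E. \tag{4.9}$$

#### Step 3: a priori estimates and passing to the limit

**Lemma 4.1.** *Consider a sequence $\delta\to0$, coefficients $(y_0,w_0)\in\mathcal K$, and solutions of (4.4) of norm one. Along a subsequence, the coefficients converge weakly and the solutions converge strongly in $\mathcal X$ to a solution $(y,w)$ of (3.1). Moreover, $\delta^{-1}(Z'\Xi)(i\epsilon)\to w(0)$.*

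*Proof.* Multiply (4.9) by a smooth cutoff equal to $1$ on $I_n$ and supported in $(n-2,n+2)$. Denote the localized unknowns by $w_n,\eta_n$, and put $N_n^*=N_{n-1}+N_n+N_{n+1}$. By (A2), the commutators with the cutoff are bounded in $H^1(\mathbb R)$. Since $J\ge\frac12$, the first equation and then the second give
$$\|\eta_n\|_{H^1}\le CH_n,\qquad \|\mathcal Tw_n'\|_{H^1}\le CH_n^2. \tag{4.10}$$

For $|n|\ge4$ we need decay. Extend $U$ from the support of the cutoff to a function $\tilde U$ with $|\tilde U|\asymp H_n$ and $\|\tilde U'\|_{H^1}\le CH_n$. By (4.10), the second equation gives
$$\|\eta_n+2\tilde U^{-1}\mathcal T\partial Jw_n\|_{H^1}\le C .$$
Substitute this in the first equation. By (A2) and $\|\mathcal T\partial Jw_n\|_{L^2}\le C$, we may commute $\tilde U^{-1}$ with $J\mathcal H$. We obtain
$$\|UBw_n+4J^2\mathcal T\Lambda w_n\|_{H^1}\le CH_n+C\delta H_n^2N_n^* .$$
The multiplier $J^2\mathcal T\Lambda$ is nonnegative, and $UB\asymp H_n^2$ on the support of $w_n$. Testing first in $L^2$ and then in $H^1$ yields
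$$\|w_n\|_{H^1}\le C/H_n+C\delta N_n^* .$$
Finally, estimate the second equation of (4.9) in the norm $\|\cdot\|_{L^2}+\epsilon\|\cdot\|_{H^1}$. Both $\mathcal T\partial Jw_n$ and $\mathcal R$ are locally bounded in this norm. Altogether,
$$N_n\le C/H_n+C\delta N_n^*. \tag{4.11}$$

By (4.10), a subsequence of $w$ converges in $H^1_{loc}$, a subsequence of $\eta$ converges in $L^2_{loc}$, and $\epsilon\eta\to0$ in $H^1_{loc}$. For the first assertion, note that the symbol of $\mathcal T\partial$ has modulus at least $c\min(|k|,1/\epsilon)$. Estimate (4.11) controls the weighted tails. Since $\|y'-\eta\|_{L^2_1}\le C\epsilon\|\eta\|_{H^1_1}$, the convergence is strong in $\mathcal X$.

Off the diagonal, $\tilde G$ converges boundedly to
$$\frac{H(\sigma)}{\xi(\sigma')-\xi(\sigma)}-\frac1{\sigma'-\sigma}.$$
Thus (4.6) gives $a\to w$ and $b\to-H\Lambda_\xi y-2Vw$. The right sides of (4.7)–(4.8) tend to zero in distributions, and the limit equations are (3.1). The last assertion follows from $\Xi(i\epsilon)=\delta a(0)-\epsilon^2\mathcal Tb'(0)$ and (4.10). ∎

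#### Step 4: the fixed point

Fix a small $\delta$. Divided by $H$, the left side of (4.4) is an operator from even pairs $k_\pm\in H^1_1$ to odd pairs in $H^1_1$. The kernel $G$, the interaction between the two boundary lines, and the commutators with $e^{-2i\theta_\pm}$ all contribute compact operators. What remains is
$$H^{-1}\Big((\delta U_\pm-\sin\theta_\pm)k_\pm\mp\cos\theta_\pm\,\mathcal Hk_\pm+\tfrac\delta2(B-U+2V)(k_++k_-)\Big).$$
We have $|B-U+2V|\le|E|\le C+|U|/4$. By (A3), linear homotopies through Fredholm operators connect this operator first to $H^{-1}(\delta U\mp\mathcal H)k_\pm$, and then to $\langle\sigma\rangle^{-1}(\sigma\mp\mathcal H)k_\pm$.

In Fourier variables, the last operator amounts to $\hat k_\pm\mapsto\hat k_\pm'\pm\hat k_\pm$ on a half-line, with no boundary condition. For the upper sign it is onto with a one-dimensional kernel. For the lower sign it is bijective. The index is therefore $1$, and (4.4) has a nonzero solution.

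By Lemma 4.1 and Proposition 3.1(1), for small $\delta$ every solution satisfies
$$|\delta^{-1}(Z'\Xi)(i\epsilon)|\ge c\|(y,w)\|_{\mathcal X}.$$
Hence (4.4)–(4.5) has a unique solution $\Phi(y_0,w_0)$, and it is uniformly bounded in $\mathcal X$.

As $\delta\to0$, such solutions converge along subsequences, strongly, to solutions of (3.1) with $w(0)=\frac12$. The margins in Proposition 3.1(2) then imply $\Phi(\mathcal K)\subset\mathcal K$ for small $\delta$.

For fixed $\delta$, the map $\Phi$ is weakly continuous. Indeed, weak convergence gives local convergence of the coefficients and of $k_\pm$ in Hölder norms, and convergence of $k_\pm$ in $L^1$. Equations (4.4)–(4.5) thus pass to the limit, and uniqueness identifies the limit. The Schauder–Tychonoff theorem provides a fixed point. By Lemma 4.1 and Proposition 3.1(3), it satisfies $e\le\frac14$ when $\delta$ is small.

#### Step 5: bounds and analyticity

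Step 1 now gives $\Omega$. The slope bound on $\mathbb R$ and property 2 follow from $|\theta|\le C\delta$, (4.1), $H\asymp\langle\xi\rangle$ and $\theta'\in L^1$. Since $\theta'\in H^1_1$, formula (4.2) shows that $u$ is $C^1$ up to the boundary from each side, with $|\nabla u|\le C/\langle x\rangle$. This last constant may depend on $\delta$.

To bound $u_1$, we work with $Z(\Sigma)$. The real part of $\int dz/(x-z)$ vanishes when the integral is truncated symmetrically at infinity. Each graph $F$ therefore contributes to $u_1$, up to sign,
$$\frac1\pi\operatorname{Im}\int\frac{F'(s)\,ds}{x-s-iF(s)} .$$
The density is bounded by $C\delta$. Since $\|\theta'\|_{L^2}\le C\delta$, its scale-invariant $C^{1/2}$ norm on intervals of length $\langle s\rangle$ is also at most $C\delta$. The part $|s|\le4\langle x\rangle$ is thus bounded by $C\delta$. In the remaining part, the leading term is odd in $s$ and cancels, and the error is bounded by $C\delta$. Hence $|u_1|\le C_*\delta$ on the boundary.

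For analyticity, take $z$ outside $\Omega$ and $\bar S$ inside, and set
$$R(z,S)=\frac{S-i-\bar u_{out}(z)}{z-i-u_{in}(\bar S)} .$$
This function is holomorphic in both variables. Tangency and the jump relation (4.2) give $R(z,\bar z)=e^{-2i\theta}$ on $\partial\Omega$. There the denominator has normal component of modulus $\cos\theta$, and $u=O(\log(2+|z|))$. So the denominator has modulus at least $c\langle z\rangle$. It follows that $|\nabla R|\le C/\langle z\rangle$ within distance $c\langle z\rangle$ of these points.

Solve $\partial_2S=iR(z,S)$ along vertical segments leaving $\Omega$, with $S=\bar z$ on $\partial\Omega$. Since $R$ is close to $1$, the point $\bar S$ moves into $\Omega$, and the solution exists over a distance $c\langle z\rangle$. The function $\partial_1S-R$ vanishes on $\partial\Omega$ and solves
$$\partial_2(\partial_1S-R)=iR_S(\partial_1S-R).$$
Thus $S$ is holomorphic. After reducing $c$, we have $|S'-1|\le C_*\delta$.

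The inverse of the conformal map $(z+S)/2$ extends $x\mapsto x+iF_\pm(x)$ to one side of the real axis. Schwarz reflection gives property 1. ∎

## 5. Closed and periodic interfaces

### 5.1. Proof of Theorem 2.1

By the symmetries in Section 1.2, it suffices to assume that the neck is heavy and to construct a solution for $0<t\le T$ that opens from a pinched curve at $t=0$. After a translation and an analytic reparametrization, the lower arc passes through the origin at $\alpha=0$ and the upper arc at $\alpha=\pi$. We may also arrange that, near both values,
$$\gamma(\alpha)=(\sin\alpha,0)+O(\sin^2\alpha).$$

We choose the constants in the order $\delta,\vartheta,\nu,r,T$. From now on, $C$ may depend on $\gamma,\delta,\vartheta,\nu$, but not on $r$ or $T$. Curves are complexified componentwise and take values in $\mathbb C^2$.

#### Step 1: the approximate solution

Put
$$f_\pm(x,t)=tF_\pm(x/t),\qquad \varrho=|\operatorname{Re}x|+t,\qquad \mathcal S=\{(x,t):t>0,\ |\operatorname{Im}x|<\vartheta\varrho\}.$$
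We call $z_\pm=(x,f_\pm)$, oriented as $\partial(t\Omega)$, the *model pair*.

On the circle, let $x=\sin\alpha$, $\varrho_r=\min(\varrho,r)$, $L=\log(1/r)$ and $\chi_\mp=(1\pm\cos\alpha)/2$. Define
$$z^0=\gamma+(\chi_-f_-+\chi_+f_+)e_2,$$
$$\mathcal D=\{(\alpha,t):0<t\le T,\ (\sin\alpha,t)\in\mathcal S,\ |\operatorname{Im}\alpha|<r(2-t/T)\}.$$
Let $\mathsf d(\alpha,\beta)=\min(|\alpha-\beta|,\varrho(\alpha)+\varrho(\beta))$. For the model pair we use the same notation, with $\varrho_r=\varrho$, $L=1$, and $|\alpha-\beta|=\infty$ for points on different graphs.

Let $Q$ be the denominator of $K$. Both $z^0$ and the model pair satisfy $|\partial_\alpha z|\le C$, $|z|\le C\varrho$ (modulo periods), and
$$|Q(z(\alpha)-z(\beta))|\ge c\,\mathsf d(\alpha,\beta)^2,\qquad |Q(z(\beta)-tq)|\ge c\,\varrho(\beta)^2. \tag{5.1}$$

To check this for $z^0$, note that $\partial_\alpha z^0=\gamma'+O(\delta)$, with a constant depending only on $\gamma$. This handles small $|\alpha-\beta|$. For other real pairs, injectivity of $\gamma$ suffices, except near $(0,\pi)$. There the arcs are Lipschitz graphs whose vertical gap is at least
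$$(f_+-f_-)(x_1)+(c_\gamma-C_\gamma\delta)x_1^2\ge c\varrho .$$
The second inequality in (5.1) holds because $q\notin\partial\Omega$. Finally, imaginary parts move points by $O(\vartheta\varrho)$, which is harmless for small $\vartheta$. The model pair is treated in the same way.

#### Step 2: estimates for the velocity

For a holomorphic curve satisfying these bounds, define
$$\mathcal V[z](\alpha)=\int\big(K(z(\alpha)-z(\beta))-K(tq-z(\beta))\big)\,\partial_\beta z\,d\beta .$$
When $\operatorname{Im}\alpha\ge-\frac c2\varrho_r$, we integrate over $\operatorname{Im}\beta=-c\varrho_r(\beta)$, with $c$ small. In the lower half of the domain we use the mirror contour.

The two definitions differ by a residue parallel to $\partial_\alpha z(\alpha)$. On the real axis their mean is $u[z](z(\alpha))-u[z](tq)$. Thus $\mathcal V\wedge\partial_\alpha z$ is holomorphic throughout the domain, and
$$(\partial_tz-\mathcal V[z])\wedge\partial_\alpha z=0 \tag{5.2}$$
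is (M) in a translating frame. We write all estimates for the first contour.

**Lemma 5.1.** *Let $e_1,\dots,e_m$ be holomorphic vector fields with $|e_j|\le\varrho^{1+\nu_j}$ and $|\partial_\alpha e_j|\le\varrho^{\nu_j}$, where $\nu_j>0$. Put $s=\sum\nu_j$. On $\mathcal D$, the $m$-th variation of $\mathcal V$ in these directions satisfies*
$$|\mathcal V^{(m)}|+\varrho_r|\partial_\alpha\mathcal V^{(m)}|\le CL\varrho^{\min(s,3/4)} .$$
*For the model pair and $s\le\frac12$, the bound is $C\varrho^s$.*

*Proof.* We have $|e_j(\alpha)-e_j(\beta)|\le C\mathsf d\,(\varrho(\alpha)+\varrho(\beta))^{\nu_j}$. Fix a large $C_0$.

Where $\varrho(\beta)\le C_0\varrho(\alpha)$, (5.1) bounds the varied integrand by
$$C\varrho(\alpha)^s/\mathsf d+C\varrho(\beta)^{s-1}.$$
Since $\mathsf d\ge c\varrho_r(\alpha)$, its integral is at most $CL\varrho(\alpha)^s$.

Where $\varrho(\beta)\ge C_0\varrho(\alpha)$, apply the mean value theorem to the difference of the kernels. The varied integrand is then at most $C\varrho(\alpha)\varrho(\beta)^{s-2}$, which gives the stated bound.

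An $\alpha$-derivative acts only on the first kernel and costs at most a factor $C/\varrho_r$. ∎

By Theorem 2.2 and analytic continuation, the model pair solves (5.2). Denoting the first component of $\mathcal V$ by $v_\pm$, we have on $\mathcal S$
$$\begin{gathered}\mathcal V-\partial_tz_\pm=v_\pm\,\partial_xz_\pm,\qquad |v_\pm\mp i|\le C_*\delta,\\ \varrho|\partial_xv_\pm|+\varrho|\partial_x\partial_tf_\pm|+|\partial_t(f_+-f_-)|\le C.\end{gathered} \tag{5.3}$$
Indeed, on the real axis $v_\pm$ is the mean of the two traces of $u_1$, plus the half residue $\pm i/(1+(\partial_xf_\pm)^2)$. Differentiating the integral gives $|\partial_x\mathcal V|\le C/\varrho$ in a sector depending only on $\delta$. The bound on $v_\pm$ follows for small $\vartheta$, as do the derivative bounds. The last bound follows on the real axis from $|\nabla u|\le C/\langle x\rangle$, and then on $\mathcal S$ from the derivative bounds.

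#### Step 3: the linearized problem near the neck

For a pair of graphs, (5.2) reads $\partial_tf_\pm=\mathcal V_2-\mathcal V_1\partial_xf_\pm$. Let $\mathcal B$ be the linearization of the right side at the model pair.

We consider pairs of functions that are continuous on $\mathcal S$ and holomorphic in $x$. With $d=\vartheta\varrho-|\operatorname{Im}x|$ and $\frac14\le\nu\le\frac12$, define
$$\|\phi\|_{Y_\nu}=\sup\varrho^{-\nu}\big(|\phi|+\sqrt{\vartheta\varrho d}\,|\phi_x|\big),$$
$$|g|_\nu=\sup\varrho^{-1-\nu}|g|,\qquad \|g\|'_\nu=\sup\varrho^{-\nu}\sqrt{\vartheta\varrho d}\,|g_{xx}|,$$
$$\|g\|_{X_\nu}=|g|_\nu+\sup\varrho^{-\nu}|g_x|+\|g\|'_\nu .$$

**Lemma 5.2.** *There are $\nu\in(\frac14,\frac12)$ and a linear operator $\mathcal G$ on $Y_{1/4}\cap Y_{1/2}$, preserving functions real on the real axis, such that $(\partial_t-\mathcal B)\mathcal G\phi=\phi$ and*
$$\|\mathcal G\phi\|_{X_\nu}\le C\|\phi\|_{Y_{1/4}}^{2-4\nu}\|\phi\|_{Y_{1/2}}^{4\nu-1}.$$

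*Proof.* Define a renormalization of $\Lambda$ by
$$\Lambda_tg(x)=\frac1\pi\int\Big(\frac{g_x(s)-g_x(x)}{x-s}+\frac{s\,g_x(s)}{s^2+t^2}\Big)ds ,$$
and write $(\mathcal Bg)_\pm=\mp\Lambda_tg_\pm+(\mathcal B_1g)_\pm$.

Move the contour below $x$. Then $(\mathcal B_1g)_\pm$ equals $-(v_\pm\mp i)\partial_xg_\pm$ plus integrals estimated as in Lemma 5.1. Cauchy's estimates give
$$\sup\varrho^{-\nu}|g_x|\le\varepsilon\|g\|'_\nu+C_\varepsilon|g|_\nu\qquad\text{for every }\varepsilon>0.$$
Hence (5.3) yields
$$\|\mathcal B_1g\|_{Y_\nu}\le C_*\delta\|g\|'_\nu+C|g|_\nu. \tag{5.4}$$

*The principal part.* We solve $\partial_tg_\pm\pm\Lambda_tg_\pm=\phi_\pm$, forward in time for the upper graph and backward for the lower one. Put
$$\phi^\uparrow(x,t)=\frac1{2\pi i}\int\frac{\phi(\zeta,t)}{(\zeta-x)^2}\,d\zeta,\qquad \phi^\downarrow=\phi_x-\phi^\uparrow ,$$
with the contour passing below $x$. The function $\phi^\uparrow$ is holomorphic everywhere above the lower boundary of $\mathcal S$. If $d'$ is the distance to that boundary and $\varrho'=|x|+t$, then
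$$|\phi^\uparrow|+d'|\partial_x\phi^\uparrow|\le C_*\|\phi\|_{Y_\nu}\,\varrho'^{\,\nu}\min\big\{1/d',(\vartheta\varrho'd')^{-1/2}\big\}.$$
The first bound comes from the integral. The second follows near the lower boundary by writing $\phi^\uparrow=\phi_x-\phi^\downarrow$. The function $\phi^\downarrow$ satisfies the mirror estimates.

Set $\Pi_\tau\phi(x,s)=\phi^\uparrow(x+i\tau,s)+\phi^\downarrow(x-i\tau,s)$, which is $\partial_xe^{-\tau\Lambda}\phi$. Define $g=\mathcal G_0\phi$ by the Duhamel formulas
$$\partial_xg_+=\int_0^t\Pi_{t-s}\phi_+(x,s)\,ds,$$
$$\partial_xg_-=\int_0^\infty\big(\Pi_s\phi_-(0,s)-\mathbf 1_{s>t}\,\Pi_{s-t}\phi_-(x,s)\big)\,ds .$$
The values $g_\pm(0,t)$ are obtained by integrating the equation at $x=0$ from $t=0$.

At $(x+i\tau,t\pm\tau)$ we have $d'\ge c(d+\tau)$ and $\varrho'\asymp\varrho+\tau$, with absolute constants. For $s\gg\varrho$, the last integrand is $O(\varrho s^{\nu-2})$. Integration therefore gives
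$$\|g\|'_\nu\le C_*\|\phi\|_{Y_\nu},\qquad \|g\|_{X_\nu}+\sup\varrho^{-\nu}|g_t|\le C\|\phi\|_{Y_\nu}. \tag{5.5}$$
Thus $(\partial_t-\mathcal B)\mathcal G_0=I-A$, where $A=\mathcal B_1\mathcal G_0$. For small $\delta$,
$$\|A\phi\|_{Y_\nu}\le\tfrac14\|\phi\|_{Y_\nu}+C|\mathcal G_0\phi|_\nu. \tag{5.6}$$

*Homogeneous functions.* The operator $A$ commutes with dilations of $(x,t)$. For $\operatorname{Re}\lambda=\nu$, let $Y^\lambda\subset Y_\nu$ consist of the functions homogeneous of degree $\lambda$. Division by $(x^2+t^2)^{\lambda/2}$ identifies these spaces with one fixed Banach space. On it, $A$ induces a holomorphic family $A(\lambda)$.

By (5.5) and the Arzelà–Ascoli theorem, $\phi\mapsto|\mathcal G_0\phi|_\nu$ is a compact seminorm on $Y^\lambda$. By (5.6) and (A4), $I-A(\lambda)$ is Fredholm of index zero.

Euler's identity $(1+\lambda)g=xg_x+tg_t$ gives $|\mathcal G_0\phi|_\nu\le C\|\phi\|_{Y_\nu}/|\lambda|$. So $I-A(\lambda)$ is invertible for large $|\operatorname{Im}\lambda|$. By (A4), it is invertible outside a discrete set. Choose $\nu\in(\frac14,\frac12)$ so that the line $\operatorname{Re}\lambda=\nu$ avoids this set.

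*General functions.* Write $\phi_s(x,t)=e^{-\nu s}\phi(e^sx,e^st)$. Consider the closed subspace of $Y_\nu$ on which the bounded functions $s\mapsto\phi_s(x,t)$ have no spectrum in $(-M,M)$. It is invariant under $A$. Bohr's inequality (A5) and (5.5) give $|\mathcal G_0\phi|_\nu\le C\|\phi\|_{Y_\nu}/M$ on it. For large $M$, the operator $I-A$ is therefore invertible on this subspace.

For $\phi\in Y_{1/4}\cap Y_{1/2}$, the Mellin transform
$$\hat\phi(\omega)=\int e^{-i\omega s}\phi_s\,ds$$
belongs to $Y^{\nu+i\omega}$. Its norm is at most $C\|\phi\|_{Y_{1/4}}^{2-4\nu}\|\phi\|_{Y_{1/2}}^{4\nu-1}$, and the same quantity bounds $\|\phi\|_{Y_\nu}$.

Take an even real $\psi\in C_c^\infty$ equal to $1$ on $[-M,M]$, and split off
$$\phi^{lo}=\frac1{2\pi}\int\psi(\omega)\hat\phi(\omega)\,d\omega .$$
The remainder $\phi-\phi^{lo}$ lies in the subspace just considered. On $\phi^{lo}$, invert $I-A$ under the integral sign. Composing the resulting right inverse with $\mathcal G_0$ defines $\mathcal G$. Every step respects complex conjugation. ∎

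#### Step 4: nonlinear estimates

Let $\mathbf n=(-\gamma_2',\gamma_1')$, so that $\mathbf n(0)=e_2$ and $\mathbf n(\pi)=-e_2$. We seek a solution $z=z^0+g\mathbf n$. Equation (5.2) becomes
$$\partial_tg=\mathcal N(g):=\frac{\mathcal W\wedge\partial_\alpha z}{\mathbf n\wedge\partial_\alpha z},\qquad \mathcal W=\mathcal V[z]-\partial_tz^0. \tag{5.7}$$

Now let $d$ be the distance to the boundary of the time slice of $\mathcal D$, so that $d\le C\varrho_r$. The pointwise quantity $\|f\|_\bullet=|f|+\sqrt{\varrho_rd}\,|f_\alpha|$ is submultiplicative. For functions continuous on $\mathcal D$, holomorphic in $\alpha$ and real on the real axis, set
$$\|\phi\|_{\mathbf Y}=\sup\varrho^{-1/2}\|\phi\|_\bullet,\qquad \|g\|_{\mathbf X_\nu}=\sup\varrho^{-\nu}\big(|g|/\varrho+\|g_\alpha\|_\bullet\big).$$
If $\|g\|_{\mathbf X_\nu}$ is small, then (5.1) persists and the denominator in (5.7) is bounded away from zero.

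Pairs on $\mathcal S$ are transferred to $\mathcal D$ by
$$\iota g=\chi_-g_-(\sin\alpha)-\chi_+g_+(\sin\alpha).$$
This map is bounded from $X_\nu$ to $\mathbf X_\nu$.

**Lemma 5.3.** *The following estimates hold, the last one for $g$ in a fixed small ball of $\mathbf X_\nu$:*
$$\|\mathcal N(0)\|_{\mathbf Y}\le CL,\qquad \|\mathcal N'(0)\iota g-\iota\mathcal Bg\|_{\mathbf Y}\le CL\|g\|_{X_\nu},$$
$$\|\mathcal N'(0)g\|_{\mathbf Y}\le CL\|g\|_{\mathbf X_{1/2}},\qquad \|\mathcal N''(g)(g_1,g_2)\|_{\mathbf Y}\le CL\|g_1\|_{\mathbf X_\nu}\|g_2\|_{\mathbf X_\nu}.$$

*Proof.* Near $0$ and $\pi$, use $x=\sin\alpha$ as the parameter. This does not change the quotient in (5.7). Near $\pi$ it exchanges the two choices of contour, which is immaterial.

The difference $z^0-z_\pm$ is $O(\varrho^2)$, and its derivative is $O(\varrho)$ in $\|\cdot\|_\bullet$. For $\|g\|_{X_\nu}\le1$, the difference $(\iota g)\mathbf n-g_\pm e_2$ is $O(\varrho^{2+\nu})$, with derivative $O(\varrho^{1+\nu})$. Also $\partial_tz^0-\partial_tz_\pm=O(\varrho^2)$ by (5.3).

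Fix a small $\varrho_0$, and suppose $\varrho(\alpha)\le\varrho_0/C_0$. On the part $\varrho(\beta)\le\varrho_0$ of the contour, interpolate linearly between $z^0$ and the model pair. The bounds (5.1) persist along this interpolation, so the proof of Lemma 5.1 applies, with one variation of exponent $1$. The remaining parts of both contours contribute $O(\varrho(\alpha))$ by the mean value theorem. So does the holomorphic difference between the periodic and planar kernels. We conclude that
$$\|\mathcal W|_{g=0}-v_\pm\partial_xz_\pm\|_\bullet\le CL\varrho^{3/4}. \tag{5.8}$$
Likewise, the first variation of $\mathcal V$ in the direction $(\iota g)\mathbf n$ differs from that of the model by at most $CL\varrho^{3/4}\|g\|_{X_\nu}$.

Substituting in (5.7) proves the first two estimates near the neck. For the first, we use $v_\pm\partial_xz_\pm\wedge\partial_xz_\pm=0$.

Away from the neck, the first kernel in $\mathcal V$ contributes $O(L)$, and the second is independent of $\alpha$. By (5.3), $\partial_tz^0$ varies by $O(1)$ there. Comparing with a point where (5.8) applies, we obtain $\|\mathcal W|_{g=0}\|_\bullet\le CL$ everywhere. Since $\varrho\asymp1$ away from the neck, the first two estimates follow there from Lemma 5.1.

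Finally, $\mathcal N$ is a smooth function of $\partial_\alpha z$ and is linear in $\mathcal W$. By Lemma 5.1, its first variation in a direction of $\mathbf X_{1/2}$ is $O(L\varrho^{1/2})$. Its second variation in directions of $\mathbf X_\nu$ is $O(L\varrho^{\min(2\nu,3/4)})$. Since $2\nu>\frac12$, the last two estimates follow. ∎

#### Step 5: splitting and the fixed point

We claim that every $\phi\in\mathbf Y$ splits linearly as $\phi=\iota\phi^n+\phi^f$, where
$$\|\phi^n\|_{Y_{1/2}}+r^{-1/4}\|\phi^n\|_{Y_{1/4}}\le C\|\phi\|_{\mathbf Y}. \tag{5.9}$$
The part $\phi^f$ will be holomorphic in the whole strip $|\operatorname{Im}\alpha|<r(2-t/T)$, will vanish at $0$ and $\pi$, and will have $C^{1/2}$ norm at most $C_r\|\phi\|_{\mathbf Y}$.

Normalize $\|\phi\|_{\mathbf Y}=1$. Where $|x|<\frac12$, the values at $\alpha$ and $\pi-\alpha$ determine a unique pair $\phi_\pm(x)$ with $\phi=\iota(\phi_-,\phi_+)$. For $|x|\le Cr$, this pair satisfies $|\phi_\pm|\le C\varrho^{1/2}$ and $|\partial_x\phi_\pm|\le Cd^{-1/2}$. It therefore has bounded $C^{1/2}$ seminorm there, up to the boundary.

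At each time, the boundary of $\mathcal S$ meets the image of the strip in two V-shaped arcs of length comparable to $r$. On each arc, let $\ell$ be the complex affine function that matches $\phi_\pm$ at the endpoints. Orient the arcs as $\partial\mathcal S$, and put
$$\mathcal C_\pm(x)=\frac1{2\pi i}\sum_{\rm arcs}\int\frac{\phi_\pm(\zeta)-\ell(\zeta)}{\zeta-x}\,d\zeta,\qquad \phi^n_\pm=\mathcal C_\pm-\mathcal C_\pm(0)+\phi_\pm(0).$$
The densities vanish at the endpoints. By (A6), $\mathcal C_\pm$ has bounded $C^{1/2}$ seminorm on each side of the arcs. Moreover, $|\mathcal C_\pm|\le Cr^{1/2}$, and $|\mathcal C_\pm'|\le Cr^{3/2}|x|^{-2}$ for $|x|\gg r$. Hence
$$|\phi^n|+\sqrt{\varrho d}\,|\phi^n_x|\le C\min(\varrho,r)^{1/2}\qquad\text{on }\mathcal S,$$
where $d$ now refers to $\mathcal S$. For $t>T$, set $\phi^n(x,t)=(2-t/T)_+\,\phi^n(xT/t,T)$. This proves (5.9).

The jump formula shows that $\phi_\pm-\phi^n_\pm$ extends holomorphically across the arcs, because $\ell$ is entire. Thus $\phi^f=\phi-\iota\phi^n$ has the claimed properties.

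Define
$$g^n=\mathcal G\phi^n,\qquad g^f(\alpha,t)=\int_0^t\phi^f(\alpha,s)\,ds,\qquad g=\iota g^n+g^f .$$
Lemma 5.2 and (5.9) give
$$\|g^n\|_{X_\nu}\le Cr^{1/2-\nu}\|\phi\|_{\mathbf Y}. \tag{5.10}$$

For $(\alpha,t)\in\mathcal D$ and $s<t$, the distance from $\alpha$ to the boundary of the strip at time $s$ is at least $d+r(t-s)/T$. Still with $\|\phi\|_{\mathbf Y}=1$, Cauchy's estimates give
$$|g^f_\alpha|+\sqrt d\,|g^f_{\alpha\alpha}|\le C_rT .$$
Where $|\operatorname{Im}\alpha|\le r/2$, this bound improves to $C_rt$. Elsewhere $\varrho\ge cr$. Finally, $|g^f|\le C_rt\varrho$, because $\phi^f$ vanishes at $0$ and $\pi$. Thus
$$\|g^f\|_{\mathbf X_{1/2}}\le C_rT^{1/2}\|\phi\|_{\mathbf Y}. \tag{5.11}$$

By construction, $\partial_tg=\iota\mathcal Bg^n+\phi$. So (5.7) holds if $\phi$ is a fixed point of
$$\begin{aligned}\phi\mapsto\mathcal N(g)-\iota\mathcal Bg^n={}&\mathcal N(0)+\big(\mathcal N'(0)\iota g^n-\iota\mathcal Bg^n\big)+\mathcal N'(0)g^f\\&+\big(\mathcal N(g)-\mathcal N(0)-\mathcal N'(0)g\big).\end{aligned}$$
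Put $\mu=Cr^{1/2-\nu}+C_rT^{1/2}$. By Lemma 5.3 and (5.10)–(5.11), this map sends $0$ to a point of norm at most $CL$. On the ball of radius $2CL$, its Lipschitz constant is at most $C'(L\mu+L^2\mu^2)$.

Choose $r$ small and then $T$ small, so that $L\mu$ is as small as needed. The contraction principle gives a solution of (5.7), with $\|g\|_{\mathbf X_\nu}\le CL\mu$.

#### Step 6: conclusion

The curve $z=z^0+g\mathbf n$ is analytic for $t>0$ and satisfies (5.1). It is therefore regular and embedded, and $|z(0,t)-z(\pi,t)|\asymp t$.

The velocity of the frame satisfies $|u[z](tq)|\le C\log(1/t)$, which is integrable. Hence
$$z(\alpha,t)+\int_0^tu[z(\cdot,s)](sq)\,ds$$
solves (M). It is within $\varepsilon_0$ of $\gamma$ in $W^{1,\infty}$ when $\delta$, $L\mu$ and $T$ are small.

The function $\partial_tg$ is bounded, and $f_\pm(x,t)\to F_\pm'(+\infty)|x|$ as $t\to0$. So the curves converge uniformly as $t\to0$. The limit is analytic away from $0$ and $\pi$. By (5.1), these two parameters give its only double point. Since $|g|\le C\varrho^{1+\nu}$, its arcs are tangent there to the graphs $F'_\pm(+\infty)|x_1|$. The two slopes are distinct by Theorem 2.2(2).

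Cauchy's estimates give $\|\kappa(t)\|_{L^\infty}\le C_r/t$. In the moving frame, the curves rescaled by $1/t$ converge locally smoothly to $\partial\Omega$. Its two graphs cannot both be straight, since they are even and have different slopes at infinity. Therefore $\|\kappa(t)\|_{L^\infty}\ge c/t$. Reversing time as in Section 1.2 completes the proof. ∎

## Appendix A. Elements of singular integral and Fredholm theory

The constants in (A1) and (A2) are independent of small $\epsilon$.

**(A1) Multipliers.** The symbols of $\mathcal T$, $\epsilon\mathcal T\partial$ and $e^{-\tau D}/\cosh\epsilon D$, for $|\tau|\le\epsilon$, are bounded and holomorphic in $|\operatorname{Im}k|<1/\epsilon$. These operators are therefore bounded on Sobolev spaces with fixed exponential or polynomial weights, and on $H^1_{ul}$. The operator $J$ is convolution with a probability measure. If $M$ is any of these four operators, the kernel bounds away from the origin give
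$$\|Mf\|_{H^j(I_n)}\le C\|f\|_{H^j(n-2,n+2)}+C\sup_m\|f\|_{L^2(I_m)},\qquad j=0,1 .$$
For $M=J\mathcal H$, the same holds with $\|f\|_{L^2}$ as the last term.

**(A2) Commutators.** The symbol $s$ of $J\mathcal H$ satisfies $|k|\,|s(k)-s(k')|\le C|k-k'|$. Young's inequality in Fourier variables gives
$$\|[J\mathcal H,m]f\|_{H^1}\le C(\|m\|_{L^\infty}+\|m'\|_{H^1})\|f\|_{L^2}.$$
The symbol of $\mathcal T\partial J$ is uniformly Lipschitz, so its commutator with a smooth cutoff is bounded on $H^1$.

**(A3) Singular integral operators.** Let $M_1$ and $\langle\sigma\rangle M_2$ be matrix functions in $H^1_{ul}$, and suppose that $M_1\pm iM_2$ have bounded inverses. Then $M_1+M_2\mathcal H$ is Fredholm on $H^1_1$. As in [12], an inverse modulo compact operators is $\tilde M_1+\tilde M_2\mathcal H$, where
$$\tilde M_1\pm i\tilde M_2=(M_1\pm iM_2)^{-1}.$$
Indeed, by truncation and smoothing, $[\mathcal H,m]$ is compact from $H^1_1$ to $H^1$ when $m\in H^1_{ul}$, and compact on $H^1$ when $m\in H^1$. The operators in Section 4 exchange even and odd functions, so their restrictions to even functions are Fredholm as well.

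**(A4) Fredholm families.** Suppose $\|A\phi\|\le\frac14\|\phi\|+p(\phi)$, where $p$ is a compact seminorm. By Peetre's lemma, $I-sA$ is semi-Fredholm for $0\le s\le1$, and so it has index zero. A holomorphic family of Fredholm operators on a connected open set that is invertible at one point is invertible outside a discrete set.

**(A5) Bohr's inequality.** If a bounded Lipschitz function $f$ on $\mathbb R$ has no spectrum in $(-M,M)$, then $\|f\|_{L^\infty}\le C_*M^{-1}\|f'\|_{L^\infty}$.

**(A6) Privalov's theorem.** The Cauchy integral of a compactly supported $C^{1/2}$ density on a Lipschitz graph is $C^{1/2}$ up to the graph from either side. Its seminorm is bounded by that of the density, times a constant depending only on the Lipschitz constant.
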